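\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Van}{Van}
\newcommand{\E}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ad}{\mathbb A}
\newcommand{\LL}{\mathcal L}
\newcommand{\rd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\sg}{\mathsf e}

\title{An unconditional Montgomery--Odlyzko law\\ for $L$-functions of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
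We construct families of cuspidal $L$-functions over $\QQ$, of growing degree, in which almost all zeros of bounded height are simple, lie on the critical line, and have the spacing statistics of large unitary matrices. No Riemann hypothesis is assumed and Fourier supports are not restricted. At the scale of the mean spacing, the $L$-functions themselves converge to the limiting characteristic polynomial of the circular unitary ensemble. The main tool is an exact expansion of family averages, which plays the role of the Borodin--Okounkov refinement of the strong Szeg\H{o} theorem.
\end{abstract}

\section{Introduction}

The zeros of an $L$-function, rescaled to unit mean spacing, are expected to resemble the sine process, that is, the determinantal point process with kernel $\sin\pi(x-y)/(\pi(x-y))$. The evidence goes back to Montgomery's work on pair correlation \cite{Mon}, extended to all orders by Rudnick and Sarnak \cite{RS}. These results concern test functions whose Fourier transforms are supported in a fixed bounded set. On windows containing many zeros this restriction costs little. There Bourgade and Kuan \cite{BK} found the complete limit law under the Riemann hypothesis, in the form of a strong Szeg\H{o} theorem; see also \cite{Rod,MR}. At the scale of the spacing the restriction is a real obstacle: the known correlations are compatible with all gaps being half-integers \cite{LR}.

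More can be said on average over a family. Katz and Sarnak \cite{KS} proved the full spacing law for curves over finite fields, when both the field and the genus become large. Over $\QQ$, the published results reach only bounded supports, even under the generalized Riemann hypothesis. For one-level densities these are $(-2,2)$ in \cite{ILS}, $(-4,4)$ in \cite{BCL}, and $(-3,3)$ with a fixed root number in \cite{CLM}. For higher densities of Dirichlet $L$-functions the range is $\sum|\xi_i|<4$ \cite{CL}. Without a Riemann hypothesis one must also locate the zeros. Mollifiers of bounded length place a fixed proportion of them on the critical line, as in \cite{CIS}.

We settle both questions, the location and the statistics of the zeros, for families whose degree grows with the conductor. Let $q$ be a large prime, let $n=n(q)$ satisfy
\begin{equation}\label{range}
(\log q)^2\le n\le q^{o(1)},\qquad\text{and put}\qquad Q=q^{n+1},\quad \LL=\log Q .
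\end{equation}
In Section 2 we recall $n$ simple supercuspidal representations $\pi_\omega$ ($\omega^n=1$) of $\PGL_n(\QQ_q)$, each of conductor $Q$ and each containing a distinguished line. Let $\mathscr F$ be the set of cuspidal automorphic representations $\pi$ of $\PGL_n$ over $\QQ$ such that $\pi_q$ is one of the $\pi_\omega$ and all other components are spherical. We write $L(s,\pi_\infty)=\prod_{l\le n}\Gamma_\RR(s+\nu_l)$, and $\varepsilon_\pi$ for the root number.

We give $\mathscr F$ the usual harmonic weights. Fix an even smooth probability density $\phi$ supported in $[-1,1]$, let $\hat\phi(z)=\int\phi(x)e^{zx}\rd x$, and set
$$
\mathbb P(\pi)\ \propto\ H(\nu)\,|c_\pi|^2,\qquad H(\nu)=\hat\phi\Big(n^{-2}\big(\textstyle\sum_l\nu_l^2\big)^{1/2}\Big)^{2n^2}.
$$
Here $c_\pi$ is the first Whittaker coefficient of the $L^2$-normalized form in $\pi$ which is spherical outside $q$ and lies in the distinguished line at $q$. By unitarity $\sum\nu_l^2$ is real, so that $H(\nu)\ge0$.

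Chhaibi, Najnudel and Nikeghbali \cite{CNN} proved that, for $\mathsf U$ Haar distributed in $\mathrm U(d)$, the function $\det(1-e^{2\pi\ii x/d}\mathsf U)/\det(1-\mathsf U)$ converges in law as $d\to\infty$ to a random entire function $\xi_\infty(x)$, whose zeros form the sine process. They conjectured the same limit for $\zeta$. Our first result proves it for $\mathscr F$.

\begin{theorem}\label{thm:1}
There is a set $\mathcal Q$ of primes, of upper relative density one, with the following property. Let $q\to\infty$ in $\mathcal Q$, let $n$ satisfy (\ref{range}), and let $t=t(q)$ be real and bounded. Then $\mathbb P(L(\frac12+\ii t,\pi)\ne0)\to1$, and
$$
x\longmapsto\frac{L(\frac12+\ii t-2\pi\ii x/\LL,\pi)}{L(\frac12+\ii t,\pi)}
$$
converges in law to $\xi_\infty$, for the topology of locally uniform convergence on $\mathbb C$. In particular its zeros converge in law to the sine process, and those in any fixed disc are all real and simple with probability tending to one.
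\end{theorem}

The second result concerns individual $L$-functions. It is a counterpart over $\QQ$ of the theorem of Katz and Sarnak. We denote by $\mu_{\rm Gau}$ the Gaudin distribution, the law of a typical gap of the sine process.

\begin{theorem}\label{thm:2}
Let $q,n$ be as in Theorem \ref{thm:1} and fix $T>0$. Let $\gamma_1<\dots<\gamma_m$ be the ordinates in $[-T,T]$ of the simple zeros of $L(s,\pi)$ on the critical line. Let $m'$ count, with multiplicity, all the other nontrivial zeros with ordinate in $[-T,T]$. Then, for every bounded continuous $f$,
$$
\frac m\LL\to\frac T\pi,\qquad \frac{m'}{\LL}\to0,\qquad
\frac1m\sum_{j<m}f\Big(\frac{\LL}{2\pi}(\gamma_{j+1}-\gamma_j)\Big)\to\int f\,\rd\mu_{\rm Gau}
$$
in probability.
\end{theorem}

Thus there is a sequence of primitive $L$-functions over $\QQ$ whose zeros of bounded height grow in number, asymptotically all satisfy the Riemann hypothesis, and obey the Montgomery--Odlyzko law. Neither theorem assumes the Ramanujan conjecture. The set $\mathcal Q$ serves only to avoid possible Siegel zeros, and can be the set of all primes if standard $L$-functions have none. The growth of the degree is essential to the proof, and we obtain nothing new about $\zeta$ itself.

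The proof starts from the Kuznetsov formula. For Dirichlet polynomials of length $Q^A$, only Weyl elements with one very large block contribute. Their total is again a Kuznetsov formula, on groups $\GL_a\times\GL_b$ with $a,b$ bounded in terms of $A$, and we evaluate its local weights as averages of Rankin--Selberg gamma factors (Section 2). As in the Borodin--Okounkov formula \cite{BO}, the first term is of Szeg\H{o} type and the others carry the microscopic corrections. A representation $\tau$ of small rank enters with a negative power of $C(\tau)^n$, where $C(\tau)$ is its analytic conductor. Hence only $C(\tau)\le q^{O(1)}$ matters. This is so small compared with $Q$ that the classical zero-free region can replace the Riemann hypothesis. We obtain all mollified moments with arbitrarily long mollifiers, as predicted by the ratios conjecture \cite{CFZ}, and these identify the limit (Section 3).

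Several of these ideas have precedents. Blomer \cite{Blo} eliminated most Weyl elements on $\GL_n$ through divisibility of the moduli. Baluyot, Chandee and Li \cite{BCL} used the Kuznetsov formula a second time to pass to forms of small conductor. The functional equation (\ref{two}) below is, at finite places, a version of one found by Yan and Zhang \cite{YZ}. We prove the form that we need at all places.

\section{Arithmetic Borodin--Okounkov formula}

The aim of this section is an exact formula for averages over $\mathscr F$. Throughout, $q$ is large in terms of all fixed parameters, and
$$\eta=(\log q)^{-3/2}.$$
Implied constants do not depend on $n$ or $q$, except in the proofs of Lemma \ref{lem:local} and Proposition \ref{prop:BO}, where only convergence is at stake. Exponents written $O(1)$ never depend on $n$ or $q$.

Let $G=\PGL_n$. We write $N$ for the upper unipotent subgroup of the group under discussion, and $\psi$ both for the standard character of $\QQ\backslash\Ad$ and for the associated generic character of $N$. Additive measures are self-dual, and on $\GL_m(\QQ_v)$ we use $|g|^{-m}\prod\rd g_{ij}$, where $|g|=|\det g|_v$.

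Let $I^+\subset\GL_n(\ZZ_q)$ consist of the matrices that are upper unipotent modulo $q$, and let $\Pi=\left(\begin{smallmatrix}0&1_{n-1}\\ q&0\end{smallmatrix}\right)$. Define a character of the image of $\langle\Pi\rangle I^+$ in $G(\QQ_q)$ by
$$\Pi\mapsto\omega,\qquad g\mapsto\psi_q\big((g_{12}+\dots+g_{n-1,n}+g_{n1}/q)/q\big)\quad(g\in I^+).$$
Transport the group and the character by $g\mapsto y_0^{-1}gy_0$, where $y_0=\diag(q^{n-1},\dots,q,1)$. This gives a compact open subgroup $K_q$ and a character $\chi_\omega$ which agrees with $\psi$ on $N\cap K_q$. The compact induction $\pi_\omega$ of $\chi_\omega$ is irreducible and supercuspidal, of conductor $Q$ \cite{GR,KL}. Its distinguished line is the $\chi_\omega$-eigenspace, whose Whittaker function is supported on $NK_q$. Since $\pi_\omega$ is an unramified twist of $\pi_1$, we have $\varepsilon(\frac12,\pi_\omega)=\omega\,\varepsilon(\frac12,\pi_1)$.

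We attach to each place a probability measure $\mu_v$ on tempered representations. For $p\ne q$ it is the Haar measure of $\SU(n)$, viewed on Satake classes. At $q$ it is uniform on the $\pi_\omega$. At infinity it is proportional to $H\,\rd\mu$, where $\rd\mu=|W_\nu(1)|^2\rd\mu_{\rm Pl}(\nu)$, $\mu_{\rm Pl}$ is the spherical Plancherel measure, and $W_\nu$ is the spherical Whittaker function of norm one.

A \emph{monomial} of length $\ell=\prod m_i$, with $q\nmid \ell$, is a product $h(\pi)=\prod c_i(m_i)$, where each $c_i$ is the coefficient sequence of one of $L(s,\pi)^{\pm1}$, $L(s,\tilde\pi)^{\pm1}$. We shall average
\begin{equation}\label{f}
f(\pi)=\varepsilon_\pi^{\,j}\,\Theta(\nu)\,h(\pi)=\prod_vf_v(\pi_v),
\end{equation}
where $j\in\ZZ$ and $\Theta$ is symmetric.

Let $\mathcal A_m$ be the generic unitary automorphic spectrum of $\GL_m$. It consists of the isobaric sums $\tau=\boxplus_i\,\sigma_i|\cdot|^{\ii t_i}$, with $\sigma_i$ cuspidal and trivial on the positive real scalars. Its spectral measure $\rd\tau$ is counting measure in the $\sigma_i$ times Lebesgue measure in the $t_i$, up to constants depending only on the ranks. We take $\mathcal A_0$ to be a point. For $\tau=(\tau_1,\tau_2)\in\mathcal A_a\times\mathcal A_b$ put
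\begin{align*}
\mathcal G_v(s,\pi_v)&=\gamma_v(\tfrac12+s,\tilde\pi\times\tau_1)\,\gamma_v(\tfrac12+s,\pi\times\tau_2),\qquad
I_v(s)=\int f_v\,\mathcal G_v(s,\cdot)\,\rd\mu_v,\\
R(s)&=\frac{L(1-2s,\tilde\tau_1\times\tilde\tau_2)\,L(1+2s,\tau_1\times\tau_2)}{L^*(1,\tau_1\times\tilde\tau_1)\,L^*(1,\tau_2\times\tilde\tau_2)} .
\end{align*}
The star denotes the leading Laurent coefficient, global $L$-functions omit the infinite place, and $R_p(s)$ will be the Euler factor of $R(s)$ at $p$.

\begin{proposition}\label{prop:BO}
For every $A\ge1$ there is $J$ with the following property. Suppose that $\ell\le Q^A$, and that $\Theta$ is entire and bounded by a polynomial in $|\nu|$ times $e^{A\LL|\re\nu|}$. Then
$$
\E f=\sum_{0\le a,b\le J}\mathcal T_{a,b}(f),\qquad
\mathcal T_{a,b}(f)=\int_{\mathcal A_a\times\mathcal A_b}\pm R(\eta)\,I_\infty(\eta)\prod_p\frac{I_p(\eta)}{R_p(\eta)}\,\rd\tau ,
$$
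with signs independent of $f$, and $\mathcal T_{0,0}(f)=\prod_v\int f_v\,\rd\mu_v$. If $h=1$ and $\Theta$ is a polynomial, then $\E f=\mathcal T_{0,0}(f)$.
\end{proposition}

Absolute convergence of these integrals is part of Lemma \ref{lem:bounds}. We set $\theta=1/(J^2+1)$. At every place, the exponents of $\tau_1,\tau_2$ are at most $\frac12-\theta$ in absolute value \cite{LRS,MS}. The Euler products are controlled by the following form of the strong Szeg\H{o} theorem.

\begin{lemma}\label{lem:szego}
Let $D(g)=\prod_i\det(1-x_ig)^{-\alpha_i}$ and $D'(g)=\prod_j\det(1-y_jg^{-1})^{-\beta_j}$ have a bounded number of factors, with $\alpha_i,\beta_j=\pm1$ and $|x_i|,|y_j|\le\rho\le\rho_0$, where $\rho_0<1$ is fixed. Then
$$
\int_{\SU(n)}|DD'|\ll1,\qquad\int_{\SU(n)}DD'=\big(1+O(\rho^{n/2})\big)\prod_{i,j}(1-x_iy_j)^{-\alpha_i\beta_j}.
$$
\end{lemma}

\begin{proof}
Expand $D$ and $D'$ in Schur functions. By the Cauchy identity, the coefficients of degree $d$ have $\ell^2$-norm $\ll(d+1)^{O(1)}\rho^d$, and the pairing of the two coefficient sequences is the stated product. On $\SU(n)$, the nonzero Schur functions of a given degree are orthonormal. So are all the Schur functions of degree less than $n$. The remaining terms contribute $\ll n^{O(1)}\rho^n$.
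\end{proof}

In particular, if $p\nmid q\ell$ and $\tau_p$ is unramified, then
\begin{equation}\label{unram}
I_p(s)=R_p(s)\big(1+O(p^{-\theta n/4})\big),\qquad\re s=\eta .
\end{equation}

We next work at one place $v$. Let $a+b\ge1$, $a,b\le J$ and $r=n-a-b$. Embed $M=\GL_a\times\GL_b$ in $G$ by $m=\diag(m_1,1_r,m_2)$, and put
$$
w=\begin{pmatrix}&&1_a\\&1_r&\\1_b&&\end{pmatrix},\quad
u(X,Y,Z)=\begin{pmatrix}1_b&Y&Z\\&1_r&X\\&&1_a\end{pmatrix},\quad
x(m)=\frac{|m_2|}{|m_1|},\quad\chi(m)=\frac{|m_2|^{\frac{n-b-1}2}}{|m_1|^{\frac{n-a-1}2}} .
$$
Let $U$ be the group of the $u(X,Y,Z)$. Let $W_\pi$ be the spherical (at $q$, the distinguished) Whittaker function of $\pi$ with $W_\pi(1)=1$, and set
\begin{equation}\label{Phi}
W_v=\int f_v(\pi)W_\pi\,\rd\mu_v(\pi),\qquad\Phi_v(m)=\chi(m)\int_UW_v(mwu)\psi^{-1}(u)\,\rd u .
\end{equation}
We shall see in the proof of Proposition \ref{prop:BO} that $W_v$ has compact support modulo $N$.

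Let $\Delta_i(g)$ be the absolute value of the lower left $i\times i$ minor of $g$, divided by $|g|^{i/n}$. It is $N$-invariant on both sides, and
\begin{equation}\label{xminor}
x(m)=\Delta_b(mwu)^{(n-2a)/r}\,\Delta_{n-a}(mwu)^{(n-2b)/r}.
\end{equation}
So $x$ is bounded above on the support of $\Phi_v$. A lower bound for $x$ bounds both minors from below, and hence confines $mwu$, modulo $N$, to a compact part of the open cell where they do not vanish. Therefore $W_v(mwu)\varphi(x(m))$ has compact support in $N\backslash M\times U$ for every $\varphi\in C_c^\infty(|\QQ_v^\times|)$.

The Kirillov pairing of Whittaker functions on $\GL_m$ is the integral of their product over $N\backslash\GL_{m-1}$. It is invariant for unitary generic representations, and the Jacquet integral respects it \cite[Appendix A]{FLO}. Let $\Phi\in C_c^\infty(N\backslash M,\psi)$, and let $V$ range over the $\psi^{-1}$-Whittaker model of $\tilde\tau_1\otimes\tau_2$. The functional $V\mapsto\int_{N\backslash M}\Phi V$ is the Kirillov pairing with a unique Whittaker function $\Phi_\tau$ of the dual representation. We put
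$$\mathcal J_\tau(\Phi)=\Phi_\tau(1).$$
By holomorphy of Jacquet integrals, this is holomorphic in the inducing parameters of $\tau$.

Finally, let $P_p(s)=L_p(2s,\tau_1\times\tau_2)^{-1}$. If $L_\infty(s,\tau_1\times\tau_2)=\prod\Gamma_\RR(s+\kappa_i)$, let $P_\infty(s)=\prod(2s+\kappa_i)$. We write $\varphi(x)=\int\tilde\varphi(s)x^s\rd s$, the integral being over a vertical line or a period of one, and $P_v\varphi$ for the function with transform $P_v\tilde\varphi$.

\begin{lemma}\label{lem:local}
For every $\varphi\in C_c^\infty(|\QQ_v^\times|)$,
$$
\mathcal J_{\tau_v}\big(\Phi_v\cdot(P_v\varphi)\circ x\big)=\int_{\re s=\eta}\tilde\varphi(s)g_v(s)\,\rd s,\qquad
g_v(s)=\pm\frac{P_v(s)I_v(s)}{\gamma_v(2s,\tau_1\times\tau_2)} .
$$
The sign is a product of values at $-1$ of the central characters of $\tau_{1,v},\tau_{2,v}$.
\end{lemma}

\begin{proof}
We use the following standard estimate \cite[\S2]{BP1}, \cite[\S2]{BP2}. Tempered Whittaker functions and their right derivatives satisfy
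\begin{equation}\label{gauge}
|W(y\kappa)|\ll_{\epsilon,B}\delta^{1/2}(y)\|y\|^\epsilon\prod_i(1+|y_i/y_{i+1}|)^{-B},
\end{equation}
for diagonal $y$ and $\kappa$ in the maximal compact subgroup, where $\delta$ is the modulus character of the Borel subgroup. Integrals $\int c(\pi)W_\pi\,\rd\mu_v$, with $c$ of polynomial growth, converge with these bounds. After a twist of the inducing data by a small parameter $s$, the Jacquet integrals obey (\ref{gauge}) locally uniformly, with $\epsilon$ replaced by $\epsilon+O(|\re s|)$.

We also use the local functional equation \cite{JPSS,Jac1}. Put $w_a=\left(\begin{smallmatrix}0&1_{n-a}\\1_a&0\end{smallmatrix}\right)$. For Whittaker functions $W$ of $\pi$ and $V$ of a representation $\sigma$ of $\GL_a$, and $0\le i<n-a$,
\begin{multline}\label{FE}
\iint W\Big(\big(\begin{smallmatrix}1&0\\0&g\end{smallmatrix}\big)\big(\begin{smallmatrix}1&0\\Y&1_a\end{smallmatrix}\big)w_a\Big)V(g)|g|^{\frac{n-a-1}2}\rd Y\rd g\\
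=\pm\gamma(\tfrac12,\pi\times\sigma)\iint W\big(\begin{smallmatrix}g&0\\X&1\end{smallmatrix}\big)V(g)|g|^{-\frac{n-a-1}2}\rd X\rd g .
\end{multline}
Here $g\in N\backslash\GL_a$, the matrix $X$ is supported in its first $i$ rows, and $Y$ in its last $n-a-1-i$ columns.

Until the last step we assume that $\tau_v$ is tempered. Put $\sigma_1=\tilde\tau_1|\cdot|^{-s}$ and $\sigma_2=\tau_2|\cdot|^s$, and let $\varrho$ denote right translation.

{\it First step.} For $V$ a Whittaker function of $\sigma_1\otimes\sigma_2$, define
$$
\mathcal B_{a,b}(W,V)=\int_{N\backslash M}\int W(m\bar u(Y))V(m)\chi(m)\,\rd Y\rd m,\qquad\bar u(Y)=wu(0,Y,0)w^{-1},
$$
where $Y$ ranges over the $b\times r$ matrices with first column zero. Define $\mathcal B_{b,a}$ by exchanging the two factors of $M$. As for the integrals in (\ref{FE}), the integrand decays rapidly in $Y$: the character identity in the third step below gives decay in one column after another. In the variable $m$, (\ref{gauge}) leaves a spare factor $x(m)^{\mp1/2}$. Both integrals thus converge absolutely for $|\re s|<\frac12$.

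Let $K$ be the maximal compact subgroup of $\GL_{a+b}$, placed in the upper left corner of $\GL_n$. Let $U'$ be the upper unipotent radical of type $(a,b)$ in $\GL_{a+b}$. Take a section $F$ of the representation induced from $\sigma_1\otimes\sigma_2$ on the lower parabolic subgroup, and put
$$
W_F(g)=\int_{U'}F(ug)(1)\psi(u)\,\rd u,\qquad
\Psi(W,W_F)=\int_{N\backslash\GL_{a+b}}W(g)W_F(g)|g|^{-\frac{r-1}2}\rd g .
$$
For small $\re s>0$ we may unfold the integral over $U'$. Indeed, $|F|$ is bounded by finitely many spherical sections of principal series with real parameters close to $(-\re s,\re s)$. The Gindikin--Karpelevich formula bounds $\int|F(uy\kappa)(1)|\rd u$ by $\delta^{1/2}(y)\|y\|^{O(\re s)}$, and (\ref{gauge}) leaves a spare factor $|y|^{1/2}$. The Iwasawa decomposition then gives
$$
\Psi(W,W_F)=\int_K\iint W\left(\left(\begin{smallmatrix}m_1&&\\X&m_2&\\&&1_r\end{smallmatrix}\right)\kappa\right)F(\kappa)(m)\,
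|m_1|^{-\frac{n-a-1}2}|m_2|^{-\frac{n-b-1}2}\rd X\rd m\,\rd\kappa .
$$
Apply (\ref{FE}) in the variable $m_1$, with $i=b$. We find
\begin{equation}\label{one}
\int_K\mathcal B_{b,a}(\varrho(w_a\kappa)W,F(\kappa))\,\rd\kappa=\pm\gamma(\tfrac12,\pi\times\sigma_1)\,\Psi(W,W_F).
\end{equation}
By holomorphy this holds for all small $|\re s|$.

{\it Second step.} Fix a small $\re s>0$. Let $w_0=\left(\begin{smallmatrix}0&1_a\\1_b&0\end{smallmatrix}\right)$, and let $F'(g)=\int_{U'}F(uw_0g)\rd u$ be the image of $F$ under the intertwining operator. Shahidi's theorem \cite{Sha} states that
$$W_{F'}=\pm\gamma(2s,\tau_1\times\tau_2)^{-1}W_F .$$
Apply (\ref{one}) to $F$, and also to $F'$ with the two factors exchanged. Since $\gamma(\frac12,\pi\times\sigma_1)^{-1}=\pm\gamma(\frac12+s,\tilde\pi\times\tau_1)$, we obtain
\begin{multline}\label{two}
\int_K\int\mathcal B_{a,b}\big(\varrho(wu(0,0,Z)w_a\kappa)W,F(\kappa)\big)\rd Z\,\rd\kappa\\
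=\pm\frac{\mathcal G_v(s,\pi)}{\gamma(2s,\tau_1\times\tau_2)}\int_K\mathcal B_{b,a}(\varrho(w_a\kappa)W,F(\kappa))\,\rd\kappa ,
\end{multline}
provided that the left side equals $\int_K\mathcal B_{a,b}(\varrho(w_b\kappa)W,F'(\kappa))\rd\kappa$. To check this, note that $w_bw_0^{-1}=ww_a$, and that
$$g\longmapsto|g|^{-\frac{r-1}2}\mathcal B_{a,b}(\varrho(ww_ag)W,\cdot)$$
is a section of the dual representation induced from the upper parabolic subgroup. Its invariance under $U'$ uses the vanishing of the first column of $Y$. Both expressions are then the integral over $M\backslash\GL_{a+b}$ of its pairing with $F$. This integral converges absolutely, by the majorants of the first step. If $ab=0$, then (\ref{two}) is just (\ref{FE}) with $i=0$.

Now fix $u'\in U$ and take $W=\varrho(w_a^{-1}u')W_\pi$. Keep $F|_K$ independent of $s$, apart from the twist by $x^s$, and integrate (\ref{two}) against $f_v(\pi)\rd\mu_v(\pi)\,\tilde\varphi(s)\rd s$. The integrand on the left becomes compactly supported, so both sides have integrands continuous in $\kappa$. We may therefore let $F$ concentrate at the identity coset. For every Whittaker function $V$ of $\tilde\tau_1\otimes\tau_2$ this yields
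\begin{equation}\label{three}
\int_{N\backslash M}\int_{U_1}W_v(mwuu')\,V(m)\chi(m)\varphi(x(m))\,\rd u\,\rd m=\int\tilde\varphi(s)\,\mathcal B_{b,a}(\varrho(u')W^s,Vx^s)\,\rd s .
\end{equation}
Here $U_1\subset U$ is defined by the vanishing of $X$ and of the first column $Y_1$ of $Y$, and
$$W^s=\pm\gamma(2s,\tau_1\times\tau_2)^{-1}\int f_v(\pi)\,\mathcal G_v(s,\pi)\,W_\pi\,\rd\mu_v(\pi).$$

{\it Third step.} We integrate (\ref{three}) against $\psi^{-1}(u')$ over $U_1\backslash U$. Write $u'=u_1\cdots u_ru_0$, where $u_i$ carries the row $X_i$ of $X$ and $u_0$ carries $Y_1$. The left side has compact support in these variables, which justifies each Fourier inversion below.

On the right, put $m'=\diag(m_2,1_r,m_1)$, and let $y_1=0,y_2,\dots,y_r$ be the columns of the unipotent variable $y$ of $\mathcal B_{b,a}$. If $i<r$ and $y_1=\dots=y_i=0$, a matrix multiplication gives
$$W^s(m'\bar u(y)u_ig)=\psi(-X_iy_{i+1})\,W^s(m'\bar u(y)g).$$
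Integration over $X_1,\dots,X_{r-1}$, in this order, therefore sets $y=0$. Next,
$$W^s(m'u_ru_0)=\psi(X_rm_1^{-1}e_1+{}^te_bm_2Y_1)\,W^s(m').$$
The last integrations thus impose $m_1e_1=e_1$ and ${}^te_bm_2={}^te_b$. The remaining integral over $N\backslash(\GL_{a-1}\times\GL_{b-1})$ converges by (\ref{gauge}), locally uniformly in the two vectors. We conclude that $\int\Phi_v\,(\varphi\circ x)\,V$ is the Kirillov pairing of $V$ with a continuous function whose value at $1$ is $\int\tilde\varphi(s)W^s(1)\rd s$.

For the factor $\GL_a$ this pairing uses the lower right copy of $\GL_{a-1}$, but it agrees with the usual one. Indeed their ratio $c(\sigma)$ is positive, duality gives $c(\sigma)c(\tilde\sigma)=1$, and complex conjugation gives $c(\tilde\sigma)=c(\sigma)$. The Kirillov model contains all smooth compactly supported functions (Gelfand--Kazhdan, and \cite{Jac2} at infinity). Hence
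$$
\mathcal J_{\tau_v}(\Phi_v\cdot\varphi\circ x)=\pm\int\tilde\varphi(s)\,\gamma(2s,\tau_1\times\tau_2)^{-1}I_v(s)\,\rd s .
$$

{\it Conclusion.} The integrand is holomorphic for $0<\re s<\frac12$, so we may take $\re s=\eta$. Replacing $\varphi$ by $P_v\varphi$ proves the lemma for tempered $\tau_v$. In general, $\tau_v$ is induced from discrete series twisted by $|\cdot|^{\lambda_i}$, with $|\re\lambda_i|\le\frac12-\theta$. The factor $P_v$ removes the poles of $L_v(2s,\tau_1\times\tau_2)$ that could meet the contour. So both sides are holomorphic for $|\re\lambda_i|<\frac12-\eta$, and they agree for imaginary $\lambda_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:BO}]
For a $\psi$-equivariant function $W$ on $G(\Ad)$ put
$$
\Kl(W)=\int_{N(\QQ)\backslash N(\Ad)}\ \sum_{\gamma\in N(\QQ)\backslash G(\QQ)}W(\gamma u)\psi^{-1}(u)\,\rd u ,
$$
and define $\Kl_M$ on $M$ in the same way.

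{\it First step.} Choose test functions on $G(\QQ_v)$ as follows. At $p\ne q$, take the Hecke function with Satake transform $f_p$. At $q$, take the combination of the idempotents of the $\chi_\omega$ with coefficients $f_q(\pi_\omega)$. At infinity, take the spherical function with transform $H\Theta$. By the spherical Paley--Wiener theorem it is supported in the ball of radius $A\LL+2$.

The integral of each test function against $\psi$ along $N$ is a constant multiple of $W_v$, the constant being independent of $f$. This is clear at $q$, follows from Shintani's formula at $p$, and is Whittaker--Plancherel inversion at infinity \cite{BP1,Wal}. In particular $W_v$ has compact support modulo $N$. The test function at $q$ is supercuspidal, so the automorphic kernel is cuspidal. Taking its Whittaker coefficient in both variables gives, for $W=\prod W_v$,
$$\Kl(W)=c\sum_{\pi\in\mathscr F}H(\nu)|c_\pi|^2f(\pi),$$
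with $c>0$ independent of $f$.

{\it Second step.} Put $y=i(n-i)/n$. The entries of $g\in K_q$ satisfy $|g_{\alpha\beta}|\le|g|^{1/n}Q^{(\beta-\alpha)/n}$. By Shintani's formula, $W_p$ is supported on cosets $Np^\lambda G(\ZZ_p)$ with $\sum|\lambda_l|\le v_p(\ell)$. On the supports of $W_q$, $W_p$ and $W_\infty$ we therefore have, respectively,
$$\Delta_i\le Q^{-y},\qquad\Delta_i\le p^{v_p(\ell)},\qquad\Delta_i\le e^{(A\LL+2)\sqrt y}.$$
If a rational $\gamma$ with $\Delta_i(\gamma)\ne0$ contributes to $\Kl(W)$, the product formula gives
$$y\LL\le A\LL+(A\LL+2)\sqrt y .$$
Hence $\min(i,n-i)\le J$ for some $J=J(A)$. If $h=1$ and $\Theta$ is a polynomial, we may take $A=0$ here, and no $0<i<n$ is possible.

The double cosets of $N$ which can contribute are represented by block antidiagonal matrices with scalar blocks \cite{Fri}. For such a matrix, $\Delta_i\ne0$ exactly at the block boundaries. In the polynomial case only the identity remains, and $\Kl(W)=W(1)=\mathcal T_{0,0}(f)$. Taking $f=1$ shows that $\mathbb P$ is well defined, and that $\Kl(W)=\E f$ for all our $f$.

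In general there is one block of size at least $n-2J$. So the representative is $\diag(\gamma_1,1_r,\gamma_2)w$ for unique $a,b\le J$, where $(\gamma_1,\gamma_2)$ is a representative of the same kind for $M$. Integrating first over $U$, we see that the terms with given $(a,b)\ne(0,0)$ add up to $\Kl_M(\Phi)$, where $\Phi=\prod\Phi_v$.

{\it Third step.} Call $\Phi_p$ basic if it is supported on $NM(\ZZ_p)$ and equals $1$ on $M(\ZZ_p)$. The Kuznetsov formula on $M$ states the following (\cite{Lap}, \cite[Appendix A]{FLO}; see \cite[\S4]{JN} for the weights). If $\Phi'=\prod\Phi'_v$ is smooth, compactly supported modulo $N$, and basic outside $S\ni\infty$, then
\begin{equation}\label{KuzM}
\Kl_M(\Phi')=\int\frac{\prod_{v\in S}\mathcal J_{\tau_v}(\Phi'_v)}{L^{S,*}(1,\tau_1\times\tilde\tau_1)L^{S,*}(1,\tau_2\times\tilde\tau_2)}\,\rd\tau .
\end{equation}
The integral is over $\tau$ unramified outside $S$, and converges absolutely. With our measures, the value of $\mathcal J_{\tau_p}$ on the basic function is the missing Euler factor, so $\rd\tau$ does not depend on $S$.

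Let $p\nmid q\ell$. By (\ref{xminor}), $x\le1$ on the support of $\Phi_p$. When $x=1$ we are in the open cell over $\ZZ_p$, which shows that $\Phi_p1_{x=1}$ is basic. By the product formula, the rational points which contribute to $\Kl_M(\Phi)$ have only finitely many values $c\in\QQ_{>0}$ of $x$ at infinity. Choose $\varphi\in C_c^\infty(\RR_{>0})$ equal to $1$ at all $c$ allowed by the local upper bounds for $x$. For each such $c$, apply (\ref{KuzM}) to
$$\Phi_\infty\cdot(\varphi\circ x)\prod_p\Phi_p1_{x=|c|_p}.$$

Consider the distribution $\mathcal D_v:\varphi\mapsto\mathcal J_{\tau_v}(\Phi_v\cdot\varphi\circ x)$. It vanishes for large $x$. By Lemma \ref{lem:local} and the Paley--Wiener theorem for a half-line, $g_v$ extends holomorphically to $\re s\ge\eta$. For finite $v$ it is bounded in vertical strips. At infinity it is $\ll(1+|s|)^{-n\eta+O(1)}$ there, since Stirling's formula gives this bound on $\re s=\eta$. As $P_v$ has no zero with $\re s\ge\frac12$, the Mellin transform of $\mathcal D_v$ on $\re s=2$ is $g_v/P_v$.

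For $p\nmid q\ell$ with $\tau_p$ unramified, write
$$
\frac{g_p(s)}{P_p(s)}=\frac{L_p(2s,\tau_1\times\tau_2)\,L_p(1+2s,\tau_1\times\tau_2)}{L_p(1,\tau_1\times\tilde\tau_1)\,L_p(1,\tau_2\times\tilde\tau_2)}\,E_p(s).
$$
Then $E_p$ is a power series in $p^{-s}$ which equals $I_p/R_p$ on $\re s=\eta$. By (\ref{unram}) and the maximum principle, $E_p=1+O(p^{-2})$ for all $\re s\ge\eta$.

Twisting both $\tau_1$ and $\tau_2$ by $|\cdot|^{\ii y}$ amounts to multiplying $\Phi$ by $x^{\ii y}$. In (\ref{KuzM}) we integrate first over $y$, which evaluates $\mathcal D_\infty$ at $c$. We then sum over $c$ by Mellin inversion. With $S$ containing $\infty$, the primes dividing $q\ell$ and those ramified in $\tau$, the result is the integral over $s=2+\ii y$ of
\begin{equation}\label{integrand}
\frac{L(2s,\tau_1\times\tau_2)}{P_\infty(s)}\cdot\frac{L^S(1+2s,\tau_1\times\tau_2)}{L^{S,*}(1,\tau_1\times\tilde\tau_1)L^{S,*}(1,\tau_2\times\tilde\tau_2)}\prod_{v\in S}g_v(s)\prod_{p\notin S}E_p(s).
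\end{equation}

{\it Conclusion.} We move the contour to $\re s=\eta$, which the decay of $g_\infty$ permits since $n\eta\to\infty$. The zeros of $P_\infty$ in this region are trivial zeros of $L(2s,\tau_1\times\tau_2)$. So the only possible poles are those of the completed $L$-function, on $\re s=\frac12$. Each comes from a pair of cuspidal constituents which are dual up to a twist. The same pair produces a pole of $L_q(1-2s,\tilde\tau_1\times\tilde\tau_2)$ at the same point. But $\mathcal G_q$ is a product of $\varepsilon$-factors, so $g_q$ is an entire function divided by this local factor. Thus no pole is crossed.

On $\re s=\eta$, the global functional equation gives
$$L^S(2s,\tau_1\times\tau_2)\prod_{v\in S}\gamma_v(2s,\tau_1\times\tau_2)^{-1}=L^S(1-2s,\tilde\tau_1\times\tilde\tau_2).$$
Hence (\ref{integrand}) equals $\pm R(s)I_\infty(s)\prod_pI_p(s)/R_p(s)$. Absorbing $\im s$ into $\tau$ gives $\mathcal T_{a,b}(f)$.
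\end{proof}

\section{Montgomery--Odlyzko law}

We begin with estimates that are uniform in $n$. We shall gain a power of $Q^\eta$, and by (\ref{range})
\begin{equation}\label{losses}
n\eta\ge n^{1/4},\qquad n^{O(n\eta)}\,e^{O(n^2/\LL)}\,Q^{O(\eta^2)}=Q^{o(\eta)} .
\end{equation}
The size of the archimedean parameter is measured by $\Omega(\nu)=\prod_l(4-\nu_l^2)^2$. On $\mathscr F$ we have $|\re\nu_l|<\frac12$ and $\{\nu_l\}=\{-\bar\nu_l\}$, so $\Omega>0$ there.

\begin{lemma}\label{lem:arch}
For each fixed integer $B\ge1$, we have $\E\,\Omega^B=\int\Omega^B\rd\mu_\infty\le n^{O(n)}$. Consequently $\int\Omega^{B\eta}\rd\mu_\infty=Q^{o(\eta)}$.
\end{lemma}

\begin{proof}
The equality is the last assertion of Proposition \ref{prop:BO}. Up to a constant, the image of $\mu$ under $\nu\mapsto|\nu|^2$ is the spectral measure at the origin of the Toda operator $-\sum\partial_l^2+\mathcal V$ on $\{\sum x_l=0\}$, where $\mathcal V=8\pi^2\sum e^{2(x_l-x_{l+1})}$ \cite{Wal}. After rescaling $\mu$, the Feynman--Kac formula reads
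$$
\int e^{-y|\nu|^2}\rd\mu=y^{-\frac{n-1}2}\,\E\exp\Big(-\int_0^y\mathcal V(\beta_s)\rd s\Big),
$$
with $\beta$ a Brownian bridge. The last expectation is at most $1$, and for $y=1$ it is at least $e^{-O(n)}$, by Jensen's inequality. Hence
$$\mu(|\nu|\le Y)\le eY^{n-1},\qquad\mu(|\nu|\le n)\ge e^{-O(n)}.$$
For imaginary $\nu$ we have $H(\nu)\le\min(1,Cn^2/|\nu|)^{2n^2}$, and $H(\nu)\ge\frac14$ if $|\nu|\le n$. A dyadic decomposition gives the bound. Jensen's inequality and (\ref{losses}) give the last claim.
\end{proof}

We write $C(\tau)=\prod_vC_v(\tau)$ for the product of the analytic conductors of $\tau_1$ and $\tau_2$. For a monomial put $d(h)=\prod d_n(m_i)$, where $d_n$ is the $n$-fold divisor function. Then $|h|\le d(h)$ on tempered parameters, and $|h|\le d(h)\ell^{1/2}$ on $\mathscr F$.

\begin{lemma}\label{lem:bounds}
Let $a,b\le J$ and $s=\eta$. Then $R\ll(nC(\tau))^{O(1)}$, $R_p^{\pm1}\ll1$, and on the supports of $\mu_\infty$ and $\mu_q$,
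$$
|\mathcal G_\infty|\le\Omega^{O(\eta)}C_\infty(\tau)^{-n\eta},\qquad|\mathcal G_q|\le Q^{-\frac34(a+b)\eta}\,C_q(\tau)^{-n\eta/4}.
$$
For $p\ne q$, $\mathcal G_p$ is a constant of modulus $C_p(\tau)^{-n\eta}$ times a product as in Lemma \ref{lem:szego}, with $\rho=p^{-\theta/2}$. Finally, for $h$ of any length, $B$ fixed, and any measurable $\Theta$ with $|\Theta|\le\Omega^B$, the integral $\mathcal T_{a,b}(f)$ converges absolutely and is $\ll Q\,d(h)\ell^{1/2}$.
\end{lemma}

\begin{proof}
The bound for $R$ follows from convexity bounds, and from Brumley's polynomial lower bounds for Rankin--Selberg $L$-functions on $\re s=1$ and for their residues \cite{Bru}. The statements at $p$ follow from the bound on the exponents and from $\varepsilon(s,\pi_p\times\sigma)=\varepsilon(s,\sigma)^n$.

By unitarity of $\tau$, $|\mathcal G_\infty|$ is a product of factors
$$
\left|\frac{\Gamma_\RR(\frac12-\eta+\kappa\pm\nu_l)}{\Gamma_\RR(\frac12+\eta+\kappa\pm\nu_l)}\right|=\exp\big(-\eta\log(3+|\kappa\pm\nu_l|)+O(\eta)\big),
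$$
where $\kappa$ runs over the archimedean parameters of $\tau$. This gives the bound at infinity.

At $q$ we use the local Langlands correspondence. The parameter of $\pi_\omega$ is irreducible, of dimension $n$ and slope $1/n$. An irreducible parameter of dimension $d<n$ has a slope $\lambda\in d^{-1}\ZZ$, so $\lambda\ne1/n$. Their tensor product therefore has conductor exponent $nd(1+\max(\lambda,1/n))$. It follows that the two $\varepsilon$-factors in $\mathcal G_q$ have total conductor at least $\max(Q^{a+b},C_q(\tau)^n)$, which gives the bound at $q$.

For the last claim use (\ref{unram}) at unramified primes not dividing $q\ell$, and the first bound of Lemma \ref{lem:szego} at the other primes $p\ne q$. The constants multiply to $O((\ell C(\tau))^{1/2})$. The number of cuspidal representations of rank at most $J$ and conductor at most $X$ is $X^{O(1)}$ \cite{BTZ}. So $\int C(\tau)^{-B'}\rd\tau<\infty$ for some $B'=B'(J)$, and Lemma \ref{lem:arch} concludes the proof.
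\end{proof}

We now choose $\mathcal Q$. In the next statement, twists by $|\cdot|^{\ii y}$ count as distinct representations, so it suffices to consider real zeros.

\begin{lemma}\label{lem:good}
There is a set $\mathcal Q$ of primes of upper relative density one such that the following holds for every $J$ and all large $q\in\mathcal Q$. If $\sigma$ is unitary cuspidal of rank at most $J$ and $\log C(\sigma)\le(\log q)^{5/4}$, then $L(\beta,\sigma)\ne0$ for $\beta\ge1-(\log q)^{-4/3}$.
\end{lemma}

\begin{proof}
There is $c=c(J)>0$ such that at most one pair $(\sigma,\beta)$ has $C(\sigma)\le X$, $\beta\ge1-c/\log X$ and $L(\beta,\sigma)=0$. Indeed, by the classical zero-free region \cite[Chapter 5]{IK}, such a $\sigma$ is self-dual and has only one such zero, with $\beta<1$. Two different $\sigma,\sigma'$ are excluded by the Landau--Page argument \cite{HR}: the Rankin--Selberg square of $1\boxplus\sigma\boxplus\sigma'$ would have four zeros close to its pole of order three.

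Call $q$ bad for $J$ if the conclusion fails, and good otherwise. Suppose that a large $q$ is bad because of a zero $1-\delta$. Put $y=\exp(\delta^{-3/4})\ge q$, and let $y<q'\le y^2$. This zero is the unique exceptional one for $\log X=(\log q')^{5/4}$, and $\delta>(\log q')^{-4/3}$. So $q'$ is good.

Whether or not there are infinitely many bad primes, we can therefore choose $y_J\to\infty$ such that all primes in $(y_J,y_J^2]$ are good for $J$. Let $\mathcal Q$ consist of the primes in these intervals.
\end{proof}

We need only crude bounds for $L$-functions of rank at most $J$. For $\re s\ge\frac34$, integrating the partial fraction expansion of $L'/L$ \cite[Proposition 5.7]{IK} gives
\begin{equation}\label{crude}
|L(s,\sigma)|^{\pm1}\le\big(C(\sigma)(3+|\im s|)\big)^{O(\log n)},
\end{equation}
provided that $s$ is at distance at least $n^{-2}$ from the poles of $L(s,\sigma)^{\pm1}$.

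Let $\mathcal K(u)=e^{\LL u^2}/(2\pi\ii u)$ and $\mathcal K_A(u)=Q^{Au}\hat\phi(\LL u)\mathcal K(u)$. We mollify the $L$-function to length about $Q^A$, by setting
$$
G_A(z)=e^{z/2}L\big(\tfrac12+\ii t+\tfrac z\LL,\pi\big)\int_{(2)}\frac{\mathcal K_A(u-1/\LL)}{L(\frac12+\ii t+u,\pi)}\,\rd u .
$$
Its random matrix counterpart is $G^{(d)}(z)=e^{z/2}\det(1-e^{-z/d}\mathsf U)/\det(1-e^{-1/d}\mathsf U)$. For a random entire function $G$ and $z\in\mathbb C^{2k}$, write
$$\mathcal M_k(G;z)=\E\prod_{i\le k}G(z_i)\prod_{i>k}\overline{G(-\bar z_i)}.$$
The ratios theorem for $\mathrm U(d)$ \cite{CFZ} shows that $\mathcal M_k(G^{(d)};z)$ converges locally uniformly to the entire function
$$
\mathcal R_k(z)=2^{-k^2}\sum_{\substack{\sg\in\{\pm1\}^{2k}\\ \sum\sg_i=0}}\ \prod_ie^{\sg_iz_i/2}(1+\sg_iz_i)^k\prod_{\sg_i=1,\ \sg_j=-1}\frac1{z_i-z_j}.
$$

\begin{proposition}\label{prop:moments}
Fix $k\ge1$ and $A\ge1$. As $q\to\infty$ in $\mathcal Q$, uniformly for bounded $t$ and $z$,
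$$\mathcal M_k(G_A;z)=\mathcal R_k(z)+O(e^{-A/2})+o(1),$$
where the constant in the $O$ does not depend on $A$.
\end{proposition}

\begin{proof}
By the maximum principle we may assume that the $|z_i|$ are fixed and distinct. The Vandermonde determinant $\Van(z/\LL)$ is then $\gg\LL^{-O(1)}$ in modulus.

{\it First step.} The entire function $\Lambda(w,\pi)=Q^{w/2}L(\frac12+w,\pi_\infty)L(\frac12+w,\pi)$ satisfies $\Lambda(w,\pi)=\varepsilon_\pi\Lambda(-w,\tilde\pi)$. We apply Cauchy's formula
$$F(z)=\sum_{\sg=\pm1}\int_{(2)}F(\sg w)\,\mathcal K(w-\sg z)\,\rd w$$
in each variable to $\Van(w)\prod_i\Lambda(\ii t+w_i,\pi)$. Let $\sg^0_i=1$ for $i\le k$ and $\sg^0_i=-1$ for $i>k$. Write $\pi^+=\pi$, $\pi^-=\tilde\pi$, and $j=-\frac12\sum\sg_i$. We obtain
\begin{multline}\label{AFE}
\Van(z/\LL)\,\mathcal M_k(G_A;z)=\sum_{\sg\in\{\pm1\}^{2k}}Q^{-\ii tj}\int\E\big[\varepsilon_\pi^{\,j}\,\Theta\,D\big]\,\Van(\sg_1w_1,\dots,\sg_{2k}w_{2k})\\
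\times\prod_{i\le2k}Q^{w_i/2}\,\mathcal K(w_i-\sg_iz_i/\LL)\,\mathcal K_A(u_i-1/\LL)\,\rd w_i\,\rd u_i ,
\end{multline}
where all variables have real part $2$, $\Theta(\nu)=\prod_l\vartheta(\nu_l)$, and
$$
D=\prod_i\frac{L(\frac12+\sg_i\ii t+w_i,\pi^{\sg_i})}{L(\frac12+\sg^0_i\ii t+u_i,\pi^{\sg_i^0})},\qquad
\vartheta(\nu)=\prod_i\frac{\Gamma_\RR(\frac12+w_i+\sg_i(\ii t+\nu))}{\Gamma_\RR(\frac12+\sg^0_i(\ii t+z_i/\LL+\nu))} .
$$

{\it Second step.} We show that Proposition \ref{prop:BO} applies to (\ref{AFE}) with a negligible error. Put $Y=\sum|\im w_i|$. For $|\re\nu|\le1$, the function $\vartheta$ is holomorphic and $\ll e^{O(Y)}(1+|\nu|)^{6k}$. Hence
$$\vartheta(\nu)=(4-\nu^2)^{4k}\int_\RR e^{\nu x}\rho(x)\,\rd x,\qquad\rho(x)\ll e^{O(Y)-|x|}.$$
Thus $\Theta=\Omega^{2k}\int_{\RR^n}e^{\nu\cdot x}\prod\rho(x_l)\,\rd x$. Restricting this integral to $\sum|x_l|\le A'\LL$ gives a multiplier allowed in Proposition \ref{prop:BO}, with parameter $A'$. For $|\re\nu_l|\le\frac12$, the discarded part is at most $e^{O(n+nY)}Q^{-A'/4}|\Omega|^{2k}$.

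Expand $D$ in monomials. We estimate the discarded part, and all monomials with $\ell>Q^{A'}$, trivially on both sides by Lemmas \ref{lem:arch} and \ref{lem:bounds}. For $f=\varepsilon_\pi^j\Theta h$ this gives
$$\E f-\sum_{a,b\le J}\mathcal T_{a,b}(f)\ll e^{O(n+nY)}Q^{1-A'/4}d(h)\,\ell^{3/4}.$$
The coefficient of $h$ in $D$ has modulus $\ell^{-5/2}$, and $\sum_hd(h)\ell^{-7/4}=e^{O(n)}$. The kernels in (\ref{AFE}) absorb $e^{O(nY)}$, and their total contribution is $Q^{O(kA)}$. We fix $A'$ so large in terms of $k$ and $A$ that the total error is $O(Q^{-1})$. This fixes $J$.

We now sum the monomials inside $\mathcal T_{a,b}$ and use Lemma \ref{lem:szego}. The integrand of $\mathcal T_{a,b}$ becomes
\begin{equation}\label{summed}
\pm R(\eta)\,I_\infty(\eta)\,I_q(\eta)\;\mathcal E\;\mathcal Z\prod_i\frac{\mathcal F_{\sg_i}(w_i)}{\mathcal F_{\sg^0_i}(u_i)},
\end{equation}
where
$$
\mathcal F_+(w)=\frac{L(1+\ii t+w-\eta,\tilde\tau_2)}{L(1+\ii t+w+\eta,\tau_1)},\qquad
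\mathcal F_-(w)=\frac{L(1-\ii t+w-\eta,\tilde\tau_1)}{L(1-\ii t+w+\eta,\tau_2)},
$$
$$
\mathcal Z=\frac{\prod_{\sg_i=1,\,\sg_{i'}=-1}\zeta(1+w_i+w_{i'})\ \prod_{i\le k<i'}\zeta(1+u_i+u_{i'})}{\prod_{\sg_i=-\sg^0_{i'}}\zeta(1+w_i+u_{i'})}.
$$
The remaining Euler product $\mathcal E$ is holomorphic when all real parts are at least $-\eta$, and there
$$\mathcal E\ll C(\tau)\prod_{p\ne q}C_p(\tau)^{-n\eta}.$$
If $a=b=0$, then $\mathcal E=1+o(1)$. We move all variables to real part $2\eta$, meeting no singularity.

For imaginary $\nu$ and $|\re w_i|\le2\eta$ we have $|\Theta|\le\Omega^{O(\eta)}e^{O(nY)}$. Indeed, near the critical line the logarithmic derivative of $\Gamma_\RR$ has bounded imaginary part, and real part of logarithmic growth. By (\ref{losses}) and Lemma \ref{lem:arch}, the factors $\Omega^{O(\eta)}$ and $e^{O(nY)}$, and the powers of the heights in (\ref{crude}), cost only $Q^{o(\eta)}$ after integration against the Gaussian kernels.

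For $x<2\eta$, let $\mathcal C(x)$ be the segment $[x-\ii,x+\ii]$ joined horizontally to the half-lines $\re w=2\eta$, $|\im w|\ge1$. Off the segment, the Gaussian kernel supplies a factor $O(Q^{-1/2})$, which makes these parts negligible.

{\it Third step.} We bound the terms with $a+b\ge1$. By Lemma \ref{lem:bounds} and (\ref{crude}), on the contours used below (\ref{summed}) is bounded, up to the costs just described, by
\begin{equation}\label{gain}
Q^{-\frac34(a+b)\eta}\,C(\tau)^{-n\eta/5}.
\end{equation}
On the lines of real part $2\eta$, the other factors of (\ref{AFE}) contribute $Q^{O(kA\eta)}$. So if $B$ is large in terms of $k$ and $A$, the $\tau$ with $C(\tau)>q^B$ contribute $O(Q^{-\eta})$.

Suppose that $C(\tau)\le q^B$. Put $\eta_0=(\eta/\LL)^{1/2}$, so that $\eta_0=o(\eta)$ and $\eta_0\LL\to\infty$. Since $\eta=o((\log q)^{-4/3})$, Lemma \ref{lem:good} allows us to move each $u_i$ to $\mathcal C(\eta_0)$, staying at distance at least $\eta$ from the zeros. This is the only use of that lemma. The mollifiers now cost $Q^{o(\eta)}$.

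Next move each $w_i$ to real part $\frac54\eta$, and write
$$\int_{(5\eta/4)}=\int_{(\eta_0)}+\Big(\int_{(5\eta/4)}-\int_{(\eta_0)}\Big).$$
The bracket is a sum of residues at the poles of $\mathcal F_{\sg_i}$. These come from the constituents of $\tau$ of the form $|\cdot|^{\ii y}$. There are at most $b$ of them for $\mathcal F_+$ and at most $a$ for $\mathcal F_-$, and they are simple for almost every $\tau$. If two variables with the same sign sit at the same pole, the Vandermonde determinant vanishes. Hence only the terms with at most $a+b$ brackets survive.

We estimate each of these by its line integrals, on which
$$\prod_i|Q^{w_i/2}|\le Q^{\frac58(a+b)\eta+o(\eta)}.$$
In view of (\ref{gain}), all terms with $a+b\ge1$ contribute $\ll Q^{-\eta/8+o(\eta)}$ to (\ref{AFE}). This is negligible even after division by $\Van(z/\LL)$.

{\it Fourth step.} Let $a=b=0$. Averaging over $\omega$ gives $I_q=0$ unless $j=0$, because $|j|\le k<n$. The Vandermonde determinant cancels the poles of $\zeta(1+w_i+w_{i'})$. Move the $u_i$ to $\mathcal C(\eta_0)$, and then the $w_i$ to $\mathcal C(-\eta)$. We cross only the poles $w_i=\sg_iz_i/\LL$, since $\zeta$ has no nontrivial zero of height at most $2$. Any term in which some $w_i$ remains on $\mathcal C(-\eta)$ is $\ll Q^{-\eta/2+o(\eta)}$.

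At the full residue, the Vandermonde determinant equals $\Van(z/\LL)$. Also, since $\sum\sg_i=0$, the gamma factors in $\vartheta$ pair off with arguments differing by $O(1/\LL)$. Thus $\log\Theta=O(\LL^{-1}\log\Omega)$, and $\int\Theta\,\rd\mu_\infty\to1$ by Lemma \ref{lem:arch}.

Finally move the $u_i$ to $\mathcal C(1/(2\LL))$. Since $\zeta(1+x/\LL)\sim\LL/x$, the residue at $u_1=\dots=u_{2k}=1/\LL$ gives $\mathcal R_k(z)+o(1)$. In each other term some $u_i$ has real part $1/(2\LL)$, so that $|Q^{A(u_i-1/\LL)}|=e^{-A/2}$. On the segments, $\mathcal Z\ll\prod_i(1+|\LL u_i|)^k$, and $\hat\phi(\LL u_i-1)$ decays faster than any power of $|\LL u_i|$. These terms are therefore $O(e^{-A/2})+o(1)$, with a constant independent of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $A=A(q)$ tend to infinity slowly. By Proposition \ref{prop:moments}, $\mathcal M_k(G_A;\cdot)\to\mathcal R_k$ locally uniformly, for every $k$. In particular all moments of $|G_A(z)|$ are bounded locally uniformly. So the $G_A$ are tight as random entire functions, and any limit point $G$ satisfies $\mathcal M_k(G;\cdot)=\mathcal R_k$. The same holds for the limit $G^{(\infty)}$ of the $G^{(d)}$.

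As $G^{(d)}(1)=e^{1/2}$, the cases $k=1,2$ give $\E|G(1)|^2=e$ and $\E|G(1)|^4=e^2$. Hence $|G(1)|^2=e$ almost surely, and
$$G(z)/G(1)=e^{-1}G(z)\overline{G(1)}.$$
All mixed moments of this function are thus determined by the $\mathcal R_k$. So are those of the Taylor coefficients of $\log(G(z)/G(1))$ at $z=1$, which are polynomials in the Taylor coefficients of $G(z)/G(1)$.

For $G^{(d)}$, the $j$-th of these logarithmic coefficients is, up to an additive and a multiplicative constant,
$$\sum_{l\ge1}(l/d)^je^{-l/d}\,\frac{\operatorname{Tr}\mathsf U^l}l,\qquad j\ge1 .$$
This is a linear statistic whose $\mathrm H^{1/2}$-norm is bounded in $d$. The Laplace transform of a real centered linear statistic is at most its limit in the strong Szeg\H{o} theorem \cite{Joh}. So the limiting coefficients are subgaussian, and their joint law is determined by its moments.

It follows that $G/G(1)$ has the law of $G^{(\infty)}/G^{(\infty)}(1)$. By \cite{CNN}, $G(0)\ne0$ almost surely, and $G(z)/G(0)$ is distributed as $e^{z/2}\xi_\infty(\ii z/2\pi)$. The mollifier cancels in $G_A(z)/G_A(0)$. This proves the nonvanishing and the convergence to $\xi_\infty$.

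The convergence of the zeros follows from Hurwitz's theorem. The limiting zeros are real and simple, so a small disc centered at one of them eventually contains exactly one zero, in a coupling with almost sure convergence. By the functional equation, the zeros in the variable $x$ are symmetric about the real axis. That zero is therefore real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\Xi_{\pi,t}$ be the point configuration $\{(\gamma-t)\LL/2\pi\}$, where $\gamma$ runs over the ordinates of the simple critical zeros. By Theorem \ref{thm:1}, it converges in law to the sine process $\Xi$, uniformly for bounded $t$.

Let $\lambda_q$ be the expected counting measure of these ordinates, divided by $\LL$. By Fatou's lemma, every vague limit point of $\lambda_q$ dominates $\rd t/2\pi$. On the other hand, Hadamard's factorization and Lemma \ref{lem:arch} give, for the sum over all nontrivial zeros,
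$$
\frac1\LL\,\E\sum_\rho\re\frac1{2-\rho}=\frac12+O\Big(\frac{n+\E\log\Omega}\LL\Big)=\frac12+o(1).
$$
All terms of the sum are positive, and $\int\re(\frac32-\ii t)^{-1}\,\rd t/2\pi=\frac12$. The simple critical zeros therefore exhaust the sum. We conclude that $\lambda_q\to\rd t/2\pi$ and $\E m'=o(\LL)$.

Now take $t$ uniform on $[-T,T]$ and independent of $\pi$. The number of points of $\Xi_{\pi,t}$ in a fixed interval converges in law, and its mean converges to the mean of the limit. It is thus uniformly integrable. Put
$$\mathcal Y_L(\Xi)=\frac1L\sum_{x\in\Xi\cap[0,L)}f(x^+-x),$$
where $x^+$ is the next point of the configuration, the term being omitted if there is none. This functional is almost surely continuous at the sine process. For fixed $L$, the average of $\mathcal Y_L(\Xi_{\pi,t})$ over $t$ differs from
$$\mathcal S=\frac\pi{T\LL}\sum_{j<m}f\Big(\frac\LL{2\pi}(\gamma_{j+1}-\gamma_j)\Big)$$
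only by boundary terms, which tend to zero in $L^1$. Consequently
$$
\limsup\E\Big|\mathcal S-\int f\,\rd\mu_{\rm Gau}\Big|\le\E\Big|\mathcal Y_L(\Xi)-\int f\,\rd\mu_{\rm Gau}\Big| .
$$
The right side tends to zero as $L\to\infty$, because the sine process is ergodic \cite{Sos}. The case $f=1$ gives $m/\LL\to T/\pi$, and the theorem follows.
\end{proof}

\end{document}
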